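\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introthm}{Theorem \ref{main}}
\newtheorem*{introcorA}{Corollary \ref{discontinuous}}
\newtheorem*{introcorB}{Corollary \ref{realisation}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\BG}{B\overline{\Gamma}_1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tr}{\mathrm{tr}}

\title[The rationality question]{On the rationality question for the Godbillon-Vey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
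\begin{abstract}
Gel'fand, Feigin and Fuks asked whether the two periods of the Godbillon-Vey class of a codimension one foliation on $S^3 \times S^3$ must have rational ratio. We construct smooth foliations for which these periods are any two prescribed real numbers. It follows that Morita's discontinuous invariant with values in $\Lambda^2_{\Q}\R$ is surjective.
\end{abstract}

\maketitle

\section{Introduction}
In \cite{GFF} Gel'fand, Feigin and Fuks found that in a smooth family of codimension one foliations the Godbillon-Vey class has trivial cup product with its own derivative. On $S^3 \times S^3$ the class is a pair $(a,b)$ of real numbers, and the ratio $a:b$ is therefore constant under deformations, as long as the pair does not vanish. All pairs with rational ratio can be obtained from Thurston's examples on $S^3$ (cf.\ \cite{Th1}, \cite{Th3}), and they asked whether these are the only ones. We answer this question in the negative.
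\begin{introthm}
For every $(a,b) \in \R^2 = H^3(S^3 \times S^3,\R)$ there is a smooth codimension one foliation on $S^3 \times S^3$ whose Godbillon-Vey class is $(a,b)$.
\end{introthm}
\noindent Morita \cite{Mor} placed the question in a general setting. Regarding the Godbillon-Vey class as a map from Haefliger's classifying space $\BG$ to $K(\R,3)$, he obtained \emph{discontinuous invariants}
\[ GV_k \colon H_{3k}(\BG) \longrightarrow H_{3k}(K(\R,3)) = \Lambda^k_{\Q}\R \]
and posed the problem of their non-triviality for $k \geq 2$. He also translated the case $k=2$ into a question about the commutativity of the Pontryagin product on the homology of the group of compactly supported diffeomorphisms of the line. Tsuboi \cite{Tsu} then settled the piecewise linear analogue, where the ratio of the periods of the discrete Godbillon-Vey class is always rational. To our knowledge the smooth case has remained open.
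\begin{introcorA}
The homomorphism $GV_2 \colon H_6(\BG) \to \Lambda^2_{\Q}\R$ is surjective.
\end{introcorA}
\begin{introcorB}
Let $M$ be a closed connected manifold with $\chi(M) = 0$ and $4 \leq \dim M \leq 8$. Then every class in $H^3(M,\R)$ is the Godbillon-Vey class of a smooth codimension one foliation. The upper bound on the dimension is not needed for classes whose periods span a $\Q$-vector space of dimension at most $2$.
\end{introcorB}

Our starting point is the way in which Bowden closes up cycles in \cite{Bow}. There a surface group relation holds up to an error. The error is turned into a product of commutators, first by a normal form theorem and then by repeating it infinitely often along the orbit of a single diffeomorphism, a device that also underlies \cite{Ma1}. We apply the same repetition to a four-dimensional error, namely the commutator of two Godbillon-Vey cycles. Bowden's copies escape to infinity, whereas ours accumulate at a point, so they must tend rapidly to the identity if the result is to be smooth. This can be arranged because the commutator is an alternating function of $(a,b)$. It is thus invariant under $SL(2,\Q)$, and a form of the Euclidean algorithm drives $(a,b)$ to zero at an exponential rate using only finitely many matrices. Most of the work lies in showing that the homologies involved shrink together with the cycles.

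\subsection*{Notation and Conventions:}
Foliations and Haefliger structures are of class $C^{\infty}$, of codimension one and transversely oriented. Homology has integral coefficients, and the homology of a group is that of the underlying discrete group. For an open interval $U$ we write $G_U$ for the group of diffeomorphisms of $\R$ with compact support in $U$, and $G = G_{\R}$. The translation by $t$ is denoted by $\tau_t$, we abbreviate $\tau = \tau_1$, and $P$ is the group of diffeomorphisms of $\R$ that commute with $\tau$. Finally $[f,g] = fgf^{-1}g^{-1}$.

\section{Whitehead products and the Pontryagin product}\label{background}
We begin with the known results that relate foliations to the homology of $G$. For increasing diffeomorphisms $f,g$ of $\R$ consider the $1$-form
\[ \beta(f,g) = (\log f' \circ g) \, d \log g'. \]
The chain rule gives
\begin{equation}\label{beta}
\beta(g,h) - \beta(fg,h) + \beta(f,gh) - \beta(f,g) = h^*\beta(f,g) - \beta(f,g).
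\end{equation}
Hence integration over $\R$ defines a $2$-cocycle on $G$, and integration over an interval of length one defines a $2$-cocycle on $P$. Both are called the Bott-Thurston cocycle and will be denoted by $B$.
\begin{thm}[Mather, Thurston; see \cite{Ma2}, \cite{Th2}, \cite{Bott}, \cite{Mor}]\label{MT}
The space $\BG$ is $2$-connected, and the universal foliated $\R$-bundle determines an isomorphism $H_*(G) \cong H_*(\Omega \BG)$ with the following properties.
\begin{enumerate}
\item If the interval $U$ lies to the left of $V$, then the Pontryagin product $x * y$ of classes coming from $G_U$ and $G_V$ is the image of their cross product under the multiplication $G_U \times G_V \to G$.
\item On $H_2(G) \cong \pi_3(\BG)$ the Godbillon-Vey number is a fixed non-zero multiple of $B$.
\end{enumerate}
\end{thm}
\begin{thm}[Thurston \cite{Th3}]\label{existence}
On a closed connected manifold of dimension at least $4$ with vanishing Euler characteristic, every Haefliger structure with trivial normal bundle is homotopic to a foliation.
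\end{thm}
By Samelson's theorem the Whitehead product of $x,y \in \pi_3(\BG)$, viewed in $\pi_4(\Omega \BG)$, has Hurewicz image $\pm(x*y - y*x)$. In order to realise periods exactly, and not only up to a multiple, we need a bound on the kernel of the Hurewicz map. The facts from homotopy theory used here can be found in \cite{Wh}.
\begin{lem}\label{exponent}
Let $Z$ be the loop space of a $2$-connected space. If $w \in \pi_4(Z)$ has trivial Hurewicz image, then $8w = 0$.
\end{lem}
\begin{proof}
The suspension $\pi_4(Z) \to \pi_5(\Sigma Z)$ is split injective, since $Z$ is a loop space. The space $\Sigma Z$ is $2$-connected and the first two stable stems have order $2$, so the kernel of the stable Hurewicz map $\pi_5^s(\Sigma Z) \to H_5(\Sigma Z)$ is annihilated by $4$. Moreover $\pi_5^s(\Sigma Z) = \pi_6(\Sigma^2 Z)$ by Freudenthal's theorem. The EHP sequence therefore gives $4 \Sigma w = \omega(u)$, where
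\[ \omega \colon H_2(Z) \otimes H_2(Z) = \pi_3(\Sigma Z) \otimes \pi_3(\Sigma Z) \longrightarrow \pi_5(\Sigma Z) \]
is the Whitehead product. Now apply the Hurewicz map of $\Omega \Sigma Z$. The left-hand side goes to zero and the right-hand side goes to $\pm(u - u^t)$, where $u^t$ is obtained by interchanging the factors. The James filtration shows that $H_2(Z) \otimes H_2(Z)$ injects into $H_4(\Omega \Sigma Z)$, so $u = u^t$. As $\omega(u^t) = -\omega(u)$, we get $2\omega(u) = 0$.
\end{proof}

\section{Sequences of diffeomorphisms}\label{sequences}
To keep track of the size of cycles and homologies we work with groups whose elements are sequences of diffeomorphisms. For $s \geq 1$ let $\|f\|_s$ be the $C^s$-norm of $f - \id$ on $\R$. By the chain rule there are constants $C_s$ with
\begin{equation}\label{estimates}
\begin{aligned}
\|fg\|_s &\leq \|g\|_s + C_s \|f\|_s && \text{ if } \|g\|_s \leq 1, \\
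\|f^{-1}\|_s &\leq C_s \|f\|_s && \text{ if } \|f\|_s \leq \tfrac12.
\end{aligned}
\end{equation}
A sequence $f = (f_j)_{j \geq 0}$ is called \emph{small} if there is a $c>0$ such that $\|f_j\|_s = O(e^{-cj})$ for every $s$. By (\ref{estimates}) the following are groups under termwise composition:
\begin{itemize}
\item $\cN_R$, the small sequences supported in $[-R,R]$, and $\cN = \bigcup_R \cN_R$;
\item $\cP$, the small sequences in $P$;
\item $\cG$, the small sequences that for some $R$ are the identity on $(-\infty,-R]$ and agree with an element of $\cP$ on $[R,\infty)$.
\end{itemize}
If $g$ lies in $\cP$ or $\cG$ and $\chi$ is a smooth cut-off function, then the maps $x \mapsto x + \chi(x/R)(g_j(x) - x)$ form a small sequence of diffeomorphisms for all large $R$. This shows that there is an extension
\[ 1 \longrightarrow \cN \longrightarrow \cG \longrightarrow \cP \longrightarrow 1. \]
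It also shows that conjugation by an element of $\cG$ or $\cP$ agrees on $\cN_R$ with conjugation by an element of $\cN$, and so acts trivially on $H_*(\cN)$.

Let $A$ be the $\Q$-vector space of real sequences that are $O(e^{-cj})$ for some $c>0$, and let $D$ be the multiplicative group of positive sequences $u$ with $u - 1 \in A$. Any finite set of elements of $A$ is divisible within $A$ by the sequence $\varepsilon_c = (e^{-cj})_{j \geq 0}$ for all sufficiently small $c>0$.

Each of these groups carries the shift $(Sf)_j = f_{j+1}$ and, for each set $I$ of indices, the endomorphism $e_I$ that replaces the terms with $j \notin I$ by the neutral element. We call a map \emph{natural} if it commutes with $S$ and with all $e_I$. We also write $\ev(f) = f_0$.

\begin{lem}\label{slow}
Conjugation by a fixed translation $\tau_t$ acts trivially on $H_1(\cN)$ and on $H_1(\cP)$.
\end{lem}
\begin{proof}
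Let $f$ be an element of either group with rate of decay $c$. Put $K_j = \lceil e^{cj/2} \rceil$ and $\eta_j = \tau_{t/K_j}$, so that $\eta \in \cP$, and define
\[ q_j = f_j^{(K_j-1)} \cdots f_j^{(1)} f_j^{(0)}, \qquad \text{where } f_j^{(i)} = \eta_j^i f_j \eta_j^{-i}. \]
By (\ref{estimates}) we have $\|q_j\|_s \leq C_s K_j \|f_j\|_s$ for large $j$, so $q$ lies in the same group as $f$. Since $(\tau_t f \tau_t^{-1})\, q = (\eta q \eta^{-1}) f$ and $\eta$ acts trivially on homology, the claim follows.
\end{proof}

We shall use two projective subgroups of $P$. For $k \in \{1,2\}$ let the universal cover of $SL(2,\R)$ act on $\R$ by identifying $x$ with the ray of angle $k \pi x$ in the plane, and call this action $\rho_k$. Suppressing $k$ from the notation, we write $n^+(a)$, $n^-(b)$ and $d(u)$, with $u>0$, for the elements of the one-parameter subgroups of $P$ given by
\[ \begin{pmatrix} 1 & a \\ 0 & 1 \end{pmatrix}, \qquad \begin{pmatrix} 1 & 0 \\ b & 1 \end{pmatrix}, \qquad \begin{pmatrix} u & 0 \\ 0 & u^{-1} \end{pmatrix}. \]
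Matrix multiplication and continuity give
\begin{align}
d(u)\, n^{\pm}(a)\, d(u)^{-1} &= n^{\pm}(u^{\pm 2} a), \label{rel1}\\
n^+(a)\, n^-(b) &= n^-(b/u)\, d(u)\, n^+(a/u) \quad \text{ if } u = 1 + ab > 0, \label{rel2}\\
\tau_t &= n^-(\tan k\pi t)\, d(\cos k \pi t)\, n^+(-\tan k \pi t) \quad \text{ if } |kt| < \tfrac12. \label{rel3}
\end{align}
For $a,b,t \in A$ and $u \in D$ the same symbols denote elements of $\cP$.

The normal form theorem that we need is the following.
\begin{thm}[Herman \cite{Her}, see also \cite{HT}]\label{Herman}
Let $\gamma$ be Diophantine. Then there are a $C^{\infty}$-neighbourhood $\mathcal{U}$ of the identity in $P$ and smooth maps $\lambda \colon \mathcal{U} \to \R$ and $h \colon \mathcal{U} \to P$ with $\lambda(\id) = 0$ and $h(\id) = \id$, such that $f = \tau_{\lambda(f)} [h(f), \tau_{\gamma}]$ for all $f \in \mathcal{U}$.
\end{thm}
\noindent The passage from periodic to compactly supported diffeomorphisms in the next two proofs is modelled on Mather's rolling-up construction \cite{Ma3}.
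\begin{prop}\label{perfect}
The groups $\cP$ and $\cN$ are perfect.
\end{prop}
\begin{proof}
If $a \in A$ and $v^{\pm 2} = 1 + \varepsilon_c$ with $c$ small, then $n^{\pm}(a) = [d(v), n^{\pm}(a/\varepsilon_c)]$ is a commutator in $\cP$. For $u \in D$ the sequence $u-1$ is a product of two elements of $A$, so $d(u)$ is a product of commutators by (\ref{rel2}). By (\ref{rel3}) the same holds for $\tau_t = (\tau_{t/m})^m$ for every $t \in A$.

Since $P$ is connected, $\cP$ is generated by the sequences $f$ all of whose terms lie in $\mathcal{U}$. The maps $\lambda$ and $h$ are continuously differentiable, so near the identity $|\lambda(f_j)|$ and each $\|h(f_j)\|_s$ are bounded by a multiple of some norm $\|f_j\|_{s'}$. Thus $(\lambda(f_j)) \in A$ and $(h(f_j)) \in \cP$. Theorem \ref{Herman} and Lemma \ref{slow} now show that $\cP$ is perfect.

For $g \in \cG$ put $\kappa(g) = g^{-1} \tau g \tau^{-1} \in \cN$. We have $\kappa(gh) = h^{-1} \kappa(g) h \, \kappa(h)$, so $\kappa$ induces a homomorphism $\cG \to H_1(\cN)$. It vanishes on $\cN$ by Lemma \ref{slow}, and is therefore trivial because $\cP$ is perfect. It remains to see that the image of $\kappa$ generates $\cN$. The group $\cN$ is generated by sequences $f$ whose terms move points by less than $\frac12$. For such an $f$ let
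\[ g_j = \lim_{m \to \infty} \tau^m (f_j \tau)^{-m}. \]
On any half-line $(-\infty,R]$ the limit is attained for an $m$ that is independent of $j$, and there $g_j$ is a product of $m$ translates of $f_j^{-1}$. Furthermore $\tau g_j = g_j f_j \tau$, so $g_j$ commutes with $\tau$ to the right of the support of $f$. Hence $g \in \cG$ and $\kappa(g) = f$.
\end{proof}

\begin{prop}\label{transfer}
There is a natural homomorphism
\[ \tr \colon H_2(\cP) \longrightarrow H_2(\cN) / (1 - \tau_*) H_2(\cN) \]
such that $B(\ev_* \tr(z)) = B(\ev_* z)$, where $\tau_*$ is induced by conjugation.
\end{prop}
\begin{proof}
Let $K_*$ be the kernel of the surjection of normalised bar complexes $C_*(\cG) \to C_*(\cP)$. The relative Hochschild-Serre spectral sequence
\[ H_p(\cP, \widetilde{H}_q(\cN)) \Longrightarrow H_{p+q}(K_*) \]
and Proposition \ref{perfect} show that $H_1(K_*) = 0$ and that the inclusion of chains induces an isomorphism $H_2(\cN) \cong H_2(K_*)$. Hence every $2$-cycle $z$ of $\cP$ lifts to a cycle $\tilde{z}$ of $\cG$. As $\tau$ acts trivially on $\cP$, the cycle $\tilde{z} - \tau_* \tilde{z}$ lies in $K_2$, and we let $\tr(z)$ be its class. A different lift changes this by an element of $(1-\tau_*)H_2(K_*)$. If $z = \partial y$ we may take $\tilde{z} = \partial \tilde{y}$, and then $\tilde{z} - \tau_*\tilde{z}$ bounds the chain $\tilde{y} - \tau_* \tilde{y} \in K_3$. So $\tr$ is well defined, and it is natural by construction.

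On a chain in $K_2$ the form $\beta \circ \ev$ has compact support, so its integral is a cochain on $K_*$ extending $B \circ \ev$. The integral of the right-hand side of (\ref{beta}) over $(-\infty,R]$ is $\int_R^{h(R)} \beta(f,g)$, which for large $R$ depends only on the images of $f,g,h$ in $P$. This cochain is therefore a cocycle on $K_*$. Its value on $\tilde{z} - \tau_* \tilde{z}$ is $\int_{R-1}^R \beta(\ev_* \tilde{z}) = B(\ev_* z)$.
\end{proof}

\section{An additive family of Godbillon-Vey cycles}\label{family}
We next construct cycles in $\cP$ that depend additively on a sequence of Godbillon-Vey numbers. As in Thurston's examples and their group-theoretic versions (cf.\ \cite{Th1}, \cite{Bro}), they come from writing a rotation as a product of commutators in projective groups. For splittings of the Godbillon-Vey homomorphism itself see \cite{KMM}. Here we need additivity in the homology of $\cP$, and we obtain it by a calculation with lifts of root subgroups in the manner of Steinberg \cite{Ste}.
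\begin{prop}\label{additive}
There are a natural homomorphism $\alpha_0 \colon A \to H_2(\cP)$ and a constant $c_0 \neq 0$ such that $B(\ev_* \alpha_0(t)) = c_0 t_0$ for all $t \in A$.
\end{prop}
\begin{proof}
Let $\sigma$ be conjugation by the reflection $x \mapsto -x$. It fixes $d(u)$ and sends $n^{\pm}(a)$ to $n^{\pm}(-a)$. The endomorphisms $\sigma$, $S$ and $e_I$ lift uniquely to the universal central extension of $\cP$, whose kernel is $H_2(\cP)$. Dividing by the $\sigma$-invariant part of this kernel gives a central extension
\[ 1 \longrightarrow C \longrightarrow E \longrightarrow \cP \longrightarrow 1 \]
on which they still act, and $\sigma$ acts on $C$ by inversion. We fix $k$ and construct preferred lifts of $d(u)$ and $n^{\pm}(a)$ to $E$.

The preimage in $E$ of each of the groups $d(D)$, $n^+(A)$ and $n^-(A)$ is abelian. Indeed, the commutator pairing of such a group with itself is bimultiplicative, and its values are fixed by $\sigma$, since $\sigma$ acts on the group by $\pm 1$. They thus have order at most $2$, and are trivial because the group is divisible.

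For any lift $\tilde{d}$ of $d(\sqrt{u})$ put $\hat{d}(u) = \tilde{d} \, \sigma(\tilde{d})$. This is independent of the lift, so $\hat{d}$ is a natural homomorphism lifting $d$, and its values are fixed by $\sigma$.

Next let $\theta_u(a)$ be the commutator of $\hat{d}(u)$ with any lift of $n^+(a)$. It is a lift of $n^+((u^2-1)a)$ and is a homomorphism in $a$. The actions of $u,v \in D$ on the abelian preimage of $n^+(A)$ commute, which gives
\begin{equation}\label{symmetry}
\theta_u((v^2-1)a) = \theta_v((u^2-1)a).
\end{equation}
Define $\hat{n}^+(a) = \theta_v(a/\varepsilon_c)$, where $v^2 = 1 + \varepsilon_c$ and $a/\varepsilon_c \in A$. Two choices of $c$ can be compared with a much smaller third one by means of (\ref{symmetry}), so $\hat{n}^+$ is a well-defined homomorphism lifting $n^+$. Again by (\ref{symmetry}) it satisfies
\begin{equation}\label{characterisation}
\hat{n}^+((u^2-1)a) = \theta_u(a) \qquad \text{ for all } u \in D, \ a \in A,
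\end{equation}
and this property characterises it. It follows that $\hat{n}^+$ is natural, that $\sigma(\hat{n}^+(a)) = \hat{n}^+(-a)$, and that (\ref{rel1}) holds for the lifts. We define $\hat{n}^-$ in the same way.

For $a,b \in A$ with $u = 1+ab > 0$ there is by (\ref{rel2}) an element $\zeta(a,b) \in C$ with
\begin{equation}\label{defect}
\hat{n}^+(a)\, \hat{n}^-(b) = \zeta(a,b)\, \hat{n}^-(b/u)\, \hat{d}(u)\, \hat{n}^+(a/u).
\end{equation}
We claim that $\zeta(a,b)^2 = 1$. Taking inverses in (\ref{defect}) and rearranging with (\ref{rel1}) gives
\[ \hat{n}^+(-a/u)\, \hat{n}^-(-bu) = \zeta(a,b)\, \hat{n}^-(-b)\, \hat{d}(u)\, \hat{n}^+(-a/u^2), \]
that is $\zeta(-a/u,-bu) = \zeta(a,b)$. Conjugating by $\hat{d}(\sqrt{u})$ turns this into $\zeta(-a,-b) = \zeta(a,b)$. On the other hand applying $\sigma$ to (\ref{defect}) gives $\zeta(-a,-b) = \zeta(a,b)^{-1}$, which proves the claim.

For $t \in A$ with all $|t_j| < \frac14$ let $s_k(t)$ be the lift of $\tau_t$ obtained by using the preferred lifts in (\ref{rel3}). Suppose that all $|t_j|$ and $|t'_j|$ are less than $\frac18$. Then (\ref{defect}) applies to the two middle factors of $s_k(t) s_k(t')$. Since a decomposition of the form $n^- d \, n^+$ is unique, this product agrees with $s_k(t+t')$ up to an element of $C$ of order at most $2$. Now put
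\[ \delta(t) = s_2(t) s_1(t)^{-1} \in C, \qquad \alpha_0(t) = 2(1 - \sigma_*)\delta(t) \in H_2(\cP), \]
noting that $1 - \sigma_*$ is well defined on $C$. Then $\alpha_0(t+t') = \alpha_0(t) + \alpha_0(t')$ for $t,t'$ as above, and the formula $\alpha_0(t) = m \, \alpha_0(t/m)$ extends $\alpha_0$ to a natural homomorphism on $A$.

It remains to evaluate $B$. Let $\hat{P} = P \times \R$ be the central extension defined by $B$. We have $B(\sigma f, \sigma g) = -B(f,g)$, so $\sigma$ lifts to $\hat{P}$ and reverses the sign on $\R$. By universality $\ev$ is covered by a $\sigma$-equivariant homomorphism $E \to \hat{P}$, which equals $\pm B \circ \ev_*$ on $C$. The action $\rho_k$ of a simply connected simple Lie group has a smooth lift $\hat{\rho}_k$ to $\hat{P}$. This lift is unique and hence $\sigma$-equivariant. By the definition of $\hat{d}$ and by (\ref{characterisation}), the preferred lifts are mapped to the corresponding values of $\hat{\rho}_k$. The same is then true of $s_k(t)$.

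The Lie algebra cocycle of $B$ is $2\int_0^1 Y_1' Y_2'' \, dx$. The Lie algebra of $\rho_k$ contains the vector fields $Y_1 = \cos(2\pi k x)\partial_x$ and $Y_2 = \sin(2 \pi k x) \partial_x$. Their bracket is $2\pi k \, \partial_x$, and on them the cocycle takes the value $(2\pi k)^3$. As $B$ vanishes on translations, $\hat{\rho}_k$ lifts $\tau_{t_0}$ to $(\tau_{t_0}, \pm 4\pi^2 k^2 t_0)$, with a sign that is independent of $k$. Thus $B(\ev_* \delta(t)) = \pm 12 \pi^2 t_0$ and $c_0 = \pm 48 \pi^2$.
\end{proof}

\section{Vanishing of the Whitehead products}\label{vanishing}
We can now show that the cycles of Section \ref{family} commute with one another. The argument has three parts.
\medskip

\textbf{Step 1:} Move the cycles into arbitrary intervals, using only homologies that decay rapidly.

\medskip

\textbf{Step 2:} Show by infinite repetition that a shift-invariant primitive class has trivial initial term.

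\medskip

\textbf{Step 3:} Use the Euclidean algorithm to make the commutator of two cycles shift-invariant.

\medskip

Here a class $z$ of positive degree in the homology of a group is \emph{primitive} if the diagonal sends it to $z \times 1 + 1 \times z$. If $\phi$ and $\psi$ are homomorphisms with commuting images, then $(\phi\psi)_* z = \phi_* z + \psi_* z$ for every primitive $z$. By the K\"unneth formula every class in $H_2(\cN)$ is primitive. Since homology commutes with direct limits, it comes from a primitive class in $H_2(\cN_R)$ for large $R$.

For an open interval $U \subseteq (0,1)$ let $\cF_U$ be the group of sequences $f$ in $G_U$ with $\|f_j\|_s = O(j^{-m})$ for all $s$ and $m$, and put $\cF = \cF_{(0,1)}$. An \emph{$R$-placement} in $U$ is a sequence of affine maps $\phi_j(x) = p_j + w_j x$ such that the intervals $\phi_j[-R,R]$ lie in a fixed compact subset of $U$ and $w_j e^{\sqrt{j}}$ is bounded above and below by positive constants. Conjugation by $\phi_j$ multiplies $\|\cdot\|_s$ by at most $O(w_j^{1-s})$, which grows subexponentially. So termwise conjugation defines a homomorphism $\phi_{\#} \colon \cN_R \to \cF_U$.

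\begin{prop}\label{transport}
For $z \in H_2(\cN_R)$ the class $(\phi_{\#})_* z \in H_2(\cF_U)$ depends only on the image of $z$ in $H_2(\cN)$, and not on $R$ or on the placement $\phi$.
\end{prop}
\begin{proof}
Changing finitely many terms of $\phi$ changes $\phi_{\#}$ by an inner automorphism of $\cF_U$. After such a change $\phi$ is an $R'$-placement for any given $R' > R$. It therefore suffices to compare two $R$-placements on a primitive class $z \in H_2(\cN_R)$, and we may disregard finitely many indices.

Any two placements are connected by three moves of the form $\phi_j' = \exp(t_j Y) \circ \phi_j$. Here $(t_j)$ is bounded and $Y$ is an affine vector field without zeros on a compact interval $J \subset U$, which for large $j$ contains the whole trajectory of $\phi_j[-R,R]$. Indeed, the field $\partial_x$ moves all centres $p_j$ to one point $p$. The field $(x-q)\partial_x$, with $q \neq p$ close to $p$, then adjusts the scales $w_j$, and $\partial_x$ moves the centres to their final positions.

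Consider one such move, and cut off $Y$ outside a neighbourhood of $J$ so that it has compact support in $U$. Put
\[ K_j = \max\big(1, \lceil |t_j| w_j^{-1/2} \rceil\big), \qquad \eta_j = \exp(t_j Y / K_j). \]
Since $|t_j|/K_j \leq w_j^{1/2}$, we have $\eta \in \cF_U$. If $K_j \geq 2$, then also $|t_j|/K_j \geq \frac12 w_j^{1/2}$. The intervals $\eta_j^i \phi_j[-R,R]$ with $0 \leq i \leq K_j$ have length $O(w_j)$, so in this case they are pairwise disjoint once $j$ is large. For the finitely many remaining indices we take $t_j = 0$. Then
\[ \psi(f)_j = \prod_{0 < i < K_j} (\eta_j^i \phi_j) f_j (\eta_j^i \phi_j)^{-1} \]
defines a homomorphism $\psi \colon \cN_R \to \cF_U$, because the factors have disjoint supports and are conjugates of $f_j$ by affine maps of scale comparable to $w_j$. Its image commutes with those of $\phi_{\#}$ and $\phi'_{\#}$, and
\[ \eta \, \big(\phi_{\#}(f) \psi(f)\big) \, \eta^{-1} = \psi(f) \phi'_{\#}(f). \]
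Thus $(\phi_{\#})_* z + \psi_* z = \psi_* z + (\phi'_{\#})_* z$.
\end{proof}
We obtain homomorphisms $\iota_U \colon H_2(\cN) \to H_2(\cF_U)$ that are compatible with inclusions of intervals and whose values are primitive. They are natural, since the shift of a placement is a placement. They satisfy $\iota_U \tau_* = \iota_U$, since $(\phi_j \circ \tau)$ is an $R$-placement whenever $\phi$ is an $(R+1)$-placement. Finally $\ev_* \iota_U = \ev_*$ as maps to $H_2(G)$. Hence
\[ \alpha_U = \iota_U \circ \tr \circ \alpha_0 \colon A \longrightarrow H_2(\cF_U) \]
is a natural homomorphism, and we write $\alpha = \alpha_{(0,1)}$. As $\ev = \ev \circ e_{\{0\}}$, the class $\ev_* \alpha_U(t) \in H_2(G)$ depends only on $t_0$. This defines a homomorphism $\xi \colon \R \to H_2(G)$, and by Propositions \ref{transfer} and \ref{additive}
\begin{equation}\label{xi}
\ev_* \alpha_U(t) = \xi(t_0), \qquad B(\xi(t_0)) = c_0 t_0.
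\end{equation}
This finishes Step 1.

Step 2 is a version in all degrees of the infinite product used in \cite{Bow}, with a parabolic fixed point in place of the point at infinity. Rapidly decreasing sequences of diffeomorphisms are packed into a single one in a similar way in \cite{Avi}.
\begin{lem}\label{repetition}
If $w \in H_n(\cF)$ is primitive and $S_* w = w$, then $\ev_* w = 0$ in $H_n(G)$.
\end{lem}
\begin{proof}
For $f \in \cF$ the diffeomorphism $\prod_{j \geq 0} \tau^j f_j \tau^{-j}$ of $[0,\infty)$ has the form $x \mapsto x + r(x)$, where $r$ and all its derivatives decay faster than any power of $x$. In the coordinate $y = -1/(x+1) \in [-1,0)$ it becomes $y \mapsto y/(1 - y\, r(x(y)))$, which is infinitely tangent to the identity at both ends. Extending by the identity gives a homomorphism $\Delta \colon \cF \to G$.

In this coordinate $\tau$ becomes $y \mapsto y/(1-y)$, which agrees on $[-1,0]$ with an element $T \in G$. We then have
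\[ \Delta(f) = \Delta_0(f) \cdot T \Delta(Sf) T^{-1}, \]
where $\Delta_0(f)$ is $f_0$ written in the coordinate $y$. The two factors are supported in $[-1,-\frac12]$ and $[-\frac12,0]$, so they commute, and $\Delta_0$ is conjugate in $G$ to $\ev$. Therefore $\Delta_* w = \ev_* w + \Delta_* S_* w$.
\end{proof}

For Step 3 let $U = (0,\frac12)$ and $V = (\frac12,1)$, and let $\mu \colon \cF_U \times \cF_V \to \cF$ be the multiplication. For $a,b \in A$ put
\[ a * b = \mu_*(\alpha_U(a) \times \alpha_V(b)), \qquad W(a,b) = a*b - b*a \in H_4(\cF). \]
The map $W$ is biadditive and alternating, and $S_* W(a,b) = W(Sa,Sb)$.
\begin{lem}\label{properties}
The classes $W(a,b)$ have the following properties.
\begin{enumerate}
\item $W(a,b)$ is primitive.
\item If $I$ and $I'$ are disjoint, then $W(e_I a, e_{I'} b) = 0$.
\item If $(a',b')$ is the image of $(a,b)$ under a matrix in $SL(2,\Q)$, then $W(a',b') = W(a,b)$.
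\end{enumerate}
\end{lem}
\begin{proof}
The classes $\alpha_U(a)$ and $\alpha_V(b)$ are primitive and map to $\alpha(a)$ and $\alpha(b)$ in $H_2(\cF)$. So the diagonal sends $a*b$ to
\[ (a*b) \times 1 + \alpha(a) \times \alpha(b) + \alpha(b) \times \alpha(a) + 1 \times (a*b). \]
The sum of the middle terms is symmetric in $a$ and $b$, which gives (1).

For (2), note that $\nu(f,g) = e_I(f) e_{I'}(g)$ is a homomorphism on all of $\cF \times \cF$. By naturality $(e_I a) * (e_{I'} b) = \nu_*(\alpha(a) \times \alpha(b))$. Likewise $(e_{I'} b) * (e_I a)$ is the image of $\alpha(b) \times \alpha(a)$ under the composition of $\nu$ with the interchange of factors. These agree because the degrees are even.

For (3), observe that $W(\frac{m}{n} b, b) = mn \, W(\frac1n b, \frac1n b) = 0$. Hence $W$ is invariant under elementary matrices, and these generate $SL(2,\Q)$.
\end{proof}

\begin{thm}\label{commute}
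For all $a_0,b_0 \in \R$ we have $\xi(a_0) * \xi(b_0) = \xi(b_0) * \xi(a_0)$ in $H_4(G)$, and the Whitehead product of $\xi(a_0)$ and $\xi(b_0)$ vanishes in $\pi_5(\BG)$.
\end{thm}
\begin{proof}
Every unit vector in $\R^2$ is sent to a vector of length less than $\frac12$ by some element of $SL(2,\R)$, and so by some element of the dense subgroup $SL(2,\Q)$. By compactness of the unit circle there is a finite set $\mathcal{M} \subset SL(2,\Q)$ such that every $v \in \R^2$ satisfies $|Mv| \leq \frac12 |v|$ for some $M \in \mathcal{M}$. Starting from $v_0 = (a_0,b_0)$ we choose $M_j \in \mathcal{M}$ inductively so that
\[ v_{j+1} = (a_{j+1},b_{j+1}) = M_j v_j, \qquad |v_{j+1}| \leq \tfrac12 |v_j|. \]
Then $a = (a_j)$ and $b = (b_j)$ lie in $A$.

Let $e_M$ be the projection onto the set of indices $j$ with $M_j = M$. The pair $(e_M S a, e_M S b)$ is the image of $(e_M a, e_M b)$ under $M$. Parts (2) and (3) of Lemma \ref{properties} thus give
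\[ W(Sa,Sb) = \sum_{M \in \mathcal{M}} W(e_M Sa, e_M Sb) = \sum_{M \in \mathcal{M}} W(e_M a, e_M b) = W(a,b). \]
So $W(a,b)$ is primitive and shift-invariant. By Lemma \ref{repetition}, (\ref{xi}) and Theorem \ref{MT} we conclude that
\[ 0 = \ev_* W(a,b) = \xi(a_0) * \xi(b_0) - \xi(b_0) * \xi(a_0). \]

By Samelson's theorem and Lemma \ref{exponent} the Whitehead product of any two values of $\xi$ is therefore annihilated by $8$. As $\xi(a_0) = 8\, \xi(a_0/8)$ and the Whitehead product is biadditive, it vanishes.
\end{proof}

\begin{thm}\label{main}
For every $(a,b) \in \R^2 = H^3(S^3 \times S^3,\R)$ there is a smooth codimension one foliation on $S^3 \times S^3$ whose Godbillon-Vey class is $(a,b)$.
\end{thm}
\begin{proof}
By (\ref{xi}) and Theorem \ref{MT} there are two values of $\xi$ with Godbillon-Vey numbers $a$ and $b$. They define a map $S^3 \vee S^3 \to \BG$, which extends to $S^3 \times S^3$ by Theorem \ref{commute}. The resulting Haefliger structure is homotopic to a foliation by Theorem \ref{existence}.
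\end{proof}
\begin{rem}
If $(a_0,b_0)$ is a contracting eigenvector of a hyperbolic matrix in $SL(2,\mathbb{Z})$, then this single matrix suffices in the proof of Theorem \ref{commute}. So irrational ratios such as the golden mean can be realised without part (2) of Lemma \ref{properties}. In general the choice of matrices depends discontinuously on $(a_0,b_0)$. Some irregularity is unavoidable, since by \cite{GFF} the foliations in Theorem \ref{main} cannot depend smoothly on $(a,b)$.
\end{rem}

\begin{cor}\label{discontinuous}
The homomorphism $GV_2 \colon H_6(\BG) \to \Lambda^2_{\Q}\R$ is surjective.
\end{cor}
\begin{proof}
The foliation of Theorem \ref{main} sends the fundamental class of $S^3 \times S^3$ to $a \wedge b$, and these elements generate $\Lambda^2_{\Q} \R$.
\end{proof}

\begin{cor}\label{realisation}
Let $M$ be a closed connected manifold with $\chi(M) = 0$ and $4 \leq \dim M \leq 8$. Then every class in $H^3(M,\R)$ is the Godbillon-Vey class of a smooth codimension one foliation. The upper bound on the dimension is not needed for classes whose periods span a $\Q$-vector space of dimension at most $2$.
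\end{cor}
\begin{proof}
Write the class as $a_1 u_1 + \dots + a_m u_m$ with $a_i \in \R$ and $u_i \in H^3(M,\Q)$, where $m$ is the dimension of the span of the periods. By Serre's theorem \cite{Ser} a non-zero multiple of each $u_i$ is the pullback of the generator under a map to $S^3$. After rescaling the $a_i$, the class is thus pulled back from $(a_1,\dots,a_m)$ under a map $M \to (S^3)^m$. If $\dim M \leq 8$ or $m \leq 2$, this map can be deformed into the $8$-skeleton. That skeleton is obtained from a wedge of $3$-spheres by attaching $6$-cells along Whitehead products. By Theorem \ref{commute} it admits a map to $\BG$ with Godbillon-Vey class $(a_1,\dots,a_m)$, and Theorem \ref{existence} completes the proof.
\end{proof}

Our results do not decide whether $GV_k$ is non-trivial for $k \geq 3$. We expect that it is surjective for all $k$, and that Corollary \ref{realisation} holds in all higher dimensions. To treat the higher Whitehead products in the same way, one would need the null-homologies given by Lemma \ref{repetition} to form rapidly decreasing sequences themselves, compatibly with the action of $SL(k,\Q)$. This would call for an analogue of Proposition \ref{transport} for classes that are not primitive.

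\end{document}
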